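# Torelli theorem for Fano threefolds of genus 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^5$ be a smooth intersection of a quadric and a cubic, and $(J(X),\Theta)$ its intermediate Jacobian. We prove, for every such $X$:

1. $\Theta$ has a point of multiplicity 6 whose tangent cone is a symmetric determinant.
2. The theta function of $J(X)$ satisfies fourth order bilinear equations of KP type.
3. $(J(X),\Theta)$ determines $X$ (global Torelli theorem).

**Contents**

0. Introduction
1. The Torelli problem: a brief survey
2. Jacobian ring of $X$
3. A sextuple point of the theta divisor
4. Bilinear equations for the theta function
5. Bilinear equations at the sextuple point
6. Recovering $X$ from its intermediate Jacobian

## 0. Introduction

We work over $\mathbb C$. A prime Fano threefold of genus 4 is a smooth complete intersection $X=\{q=F=0\}\subset\mathbb P(V)$, where $\dim V=6$, $\deg q=2$ and $\deg F=3$. These threefolds have 34 moduli, and $J(X)$ is a principally polarized abelian variety of dimension 20. Our main result is the following.

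**Theorem 0.1.** (Global Torelli theorem.) *Let $X$, $X'$ be smooth intersections of a quadric and a cubic in $\mathbb P^5$. If $J(X)\cong J(X')$ as principally polarized abelian varieties, then $X\cong X'$.*

Neither threefold is assumed general, and the quadrics may be singular. The proof combines two properties of the theta function, which we now state.

Let $q_i,F_i$ be the partial derivatives and $\mu,\nu$ two auxiliary variables. Put
$$\mathcal J=\langle \mu q_i+\nu F_i,\ \nu q\rangle,\qquad E=(\mu V^*\oplus\nu S^2V^*)/\mathcal J,\qquad T=E^*\subset V\oplus S^2V .$$
Then $E\cong H^{2,1}(X)$, so $T$ is the tangent space of $J(X)$. A point of $T$ is a pair $(y,z)$ consisting of a vector and a symmetric $6\times6$ matrix. Define forms of degrees 6 and 7 on $T$:
$$P=\det z,\qquad \tilde P={}^ty\,\mathrm{adj}(z)\,y .$$
A *theta function* of $J(X)$ means a function $e^{h(u)}\theta(p+u)$ of $u\in T$, where $\theta$ is the Riemann theta function, $p\in T$, and $h$ is a polynomial of degree $\le2$. We write $O(k)$ for terms of degree $\ge k$.

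**Theorem 0.2.** *$J(X)$ is indecomposable, and has a theta function $f$ of the following form.*

(a) *If $q$ is nondegenerate, $f=P-\epsilon\tilde P+O(8)$ with $\epsilon\ne0$.*

(b) *If $q$ is degenerate, $f=P+O(8)$, and $af+\partial_bf=\tilde P+O(9)$ for some affine function $a$ and some $b\in T$.*

For $r\in\mathrm{Sym}\,T$ we use Hirota's notation
$$(r(D)f\cdot g)(u)=r(\partial_h)\,f(u+h)g(u-h)|_{h=0}.$$
Since $E=H^1(T_X(-1))$, each $t\in V^*$ defines a cubic $c^t\in S^3T$ by $c^t(\xi_1\xi_2\xi_3)=\int_Xt\,\xi_1\xi_2\xi_3$.

**Theorem 0.3.** *For every $t\in V^*$ there is a 13-dimensional space of vectors $\zeta\in T$ such that*
$$(\zeta c^t)(D)\,\theta\cdot\theta\ \in\ \langle\theta^2,\ D_iD_j\,\theta\cdot\theta\rangle .$$

Section 1 reviews earlier work and states the results we quote. Section 2 contains algebraic preliminaries. Theorems 0.2 and 0.3 are proved in Sections 3 and 4. In Sections 5 and 6 we insert the expansion belonging to $X'$ into the equations belonging to $X$, and deduce that the two Jacobian rings agree. In this way we avoid having to classify the singular points of $\Theta$.

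## Section 1. The Torelli problem: a brief survey

The global Torelli theorem for cubic threefolds is due to Clemens and Griffiths [7] and Tyurin [26]. Beauville [3] recovered the cubic as the tangent cone at the unique singular point of $\Theta$. For intersections of three quadrics and quartic double solids see Debarre [8], [9].

Logachev [20] carried the method of [7] over to genus 6 and showed, under a generality condition, that the surface of conics determines the threefold. In that genus the period map has fibres of positive dimension [10].

Donagi's symmetrizer method [11] gives generic Torelli theorems for hypersurfaces. Terasoma [25] and Konno [17] extended it to many complete intersections. It needs the tangent space to the image of the period map as input, so it does not apply to a single given period point. We know of no earlier global Torelli theorem in genus 4.

Several ideas below come from elsewhere.

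- Theorem 0.2 is analogous to the osculating cone theorem of Kempf and Schreyer [15] for curves.
- Normalizing a theta function by the discriminant and expanding it in covariants goes back to Klein [16]; see also [6].
- The integrable system of Section 4 is due to Markushevich [21] and Iliev and Manivel [14], following Donagi and Markman [12]. We construct its 2-form from cycles, as in [18]. That it should admit a symplectic compactification is remarked in [19].
- Invariance of components of $\{\theta=\partial_\zeta\theta=0\}$ under a vector field also appears in work on the KP equation [1].

We use the following results.

**Theorem 1.1.** ([4]) *For cubic fivefolds and for the threefolds $X$, the vanishing cycles are primitive and the monodromy group has finite index in the integral symplectic group. For cubic fivefolds it fixes a theta characteristic.*

**Theorem 1.2.** ([23]; [19, Theorem 1.1]; [24, Theorems 2, 3]) *Let $(M,\omega)$ be a smooth quasi-projective symplectic variety of dimension $2g$, such that $\omega$ extends holomorphically to a smooth compactification. Let $\pi:M\to B$ be a morphism to a normal projective variety, whose image has complement of codimension $\ge2$. Suppose that the very general fibre is a simple Lagrangian abelian variety and that $\pi$ is not isotrivial.*

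*Then $M$ is open in a projective, $\mathbb Q$-factorial, terminal, irreducible symplectic variety $\bar M$, and $\pi$ extends to an equidimensional morphism $\bar M\to B$. The form $\beta(\alpha,\alpha')=\int\alpha\alpha'(\omega\bar\omega)^{g-1}$ on divisor classes satisfies Fujiki's relation $\alpha^{2g}=\kappa\,\beta(\alpha,\alpha)^g$ with $\kappa>0$.*

**Theorem 1.3.** ([13]) *An irreducible theta divisor is normal.*

**Theorem 1.4.** ([2]) *$H^3(\,\cdot\,,\mathbb Z)$ of a smooth projective rational variety is torsion free.*

## Section 2. Jacobian ring of $X$

Since $X$ is smooth, either $q$ is nondegenerate, or $\ker q=\mathbb Cv$ and $F(v)\neq0$. We write $y_\ell=\mu\ell$ and $z_{\ell m}=\nu\ell m$ for the coordinate functions on $T$, where $\ell,m\in V^*$.

The kernel $T_0$ of $z:T\to S^2V$ is $\ker q\oplus0$. The image of $z$ is $\mathcal Q^\perp$, where $\mathcal Q=\langle q\rangle$ in the nondegenerate case and $\mathcal Q=\langle q,\partial_vF\rangle$ in the degenerate case.

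Put
$$R=\mathbb C[x_1,\dots,x_6,\mu,\nu]/(q,\ F,\ \mu q_i+\nu F_i).$$
Let $R^k_d$ be the part of degree $k$ in $(\mu,\nu)$ and of degree $d$ in $(x,\mu)$. Thus $R^1_0=\mathbb C\nu$, $R^1_1=\nu V^*\oplus\mathbb C\mu$ and $R^1_2=E$.

**Lemma 2.1.** *We have $R^1_d=H^1(T_X(d-3))$, $\dim R^1_3=34$ and $R^3_7\cong\mathbb C$. Multiplication gives isomorphisms $R^2_4\cong(R^1_3)^*$, $R^3_6\cong V$, and an injection $R^2_2\hookrightarrow(R^1_5)^*$.*

**Proof.** Let $\mathcal E$ be the kernel of $V\otimes\mathcal O_X(1)\to\mathcal O_X(2)\oplus\mathcal O_X(3)$. Line bundles on $X$ have no $H^1$ or $H^2$. So the Koszul resolution of $\wedge^k\mathcal E$ gives $R^k_d=H^k(\wedge^k\mathcal E(d-3k))$ for $k=1,2$, and for $k=3$, $d\ge6$.

The sequences $0\to\wedge^{k-1}T_X\to\wedge^k\mathcal E\to\wedge^kT_X\to0$ now give maps $R^k_d\to H^k(\wedge^kT_X(d-3k))$, multiplicative up to nonzero constants. On a complete intersection threefold,
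$$H^0(\Omega^1(1))=H^0(\Omega^2(2))=0,\qquad H^1(\Omega^1(j))=0\quad(j\ne0).$$
By Serre duality, the maps are therefore bijective for $k=1$ and for $(k,d)=(2,4),(3,6),(3,7)$, and injective for $(k,d)=(2,2)$. Since $K_X=\mathcal O(-1)$, Serre duality gives the stated pairings. Finally $H^0(T_X)=0$, so $\dim R^1_3=20+49-35=34$. $\square$

We regard $S^kT$ as the dual of $S^kE$. For $c\in S^3T$ and $Q\in S^2E$ define $c[Q]\in T$ by $\xi(c[Q])=c(\xi Q)$. Put
$$I=\ker(S^2E\to R^2_4),\qquad C=\{c^t: t\in V^*\}=(R^3_6)^*,\qquad\tilde C=\{c\in S^3T: c[I]=0\}.$$
By Lemma 2.1, $R^1_3=I^\perp\subset S^2T$, and the contraction of $c^t$ with $\xi\in E$ is $t\xi\in R^1_3$.

Let $I_z$ be spanned by the quadrics $Q_{\ell m}=z_{\ell\ell}z_{mm}-z_{\ell m}^2$; equivalently, by the $2\times2$ minors of $z$. Let $I_y$ be spanned by the quadrics $y_\ell z_{mn}-y_mz_{\ell n}$.

**Lemma 2.2.** *$I=I_z+I_y+\mathbb C\,q(y)$, and $\dim\tilde C/C\le1$. If $T_0=\mathbb Ce\ne0$, then $I$ vanishes at $e$ and $\tilde C=C\oplus\mathbb Ce^3$.*

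**Proof.** The quadrics defining $I_z$ and $I_y$ exchange indices between two factors of a monomial. They therefore generate the kernel of $\mathrm{Sym}(\mu V^*\oplus\nu S^2V^*)\to\mathbb C[x,\mu,\nu]$.

Modulo multiples of $\mathcal J$, Euler's identity $\sum x_i(\mu q_i+\nu F_i)=2\mu q+3\nu F$ reduces the relations of $R^2_4$ to $\mu^2q=q(y)$. The relations of $R^3_6$ are spanned by $EI$ and $\mu^3F=F(y)$. At $e=(v,0)$ the quadrics of $I$ vanish and $F(y)$ does not. $\square$

**Lemma 2.3.** *Let $A\subset V^*$ be a hyperplane.*

(a) *$AR^1_{d-1}=R^1_d$ for $d\ge4$. This also holds for $d=3$, unless $q$ is degenerate and $A=v^\perp$. In that case $AE$ has codimension 1 in $R^1_3$ and contains $\nu S^3V^*$.*

(b) *An element of $R^2_2$ annihilated by $A^2$ is zero.*

(c) *For $d=0,1$ the Koszul sequence $0\to R^1_d\to A^*\otimes R^1_{d+1}\to\wedge^2A^*\otimes R^1_{d+2}$ is exact.*

**Proof.** (a) Let $A=x^\perp$ and $s(x)=1$. The $\mathbb C[s]$-module $R^1/AR^1$ is generated by $\mu,\nu$, subject to annihilation by $q(x)s^2$ and $F(x)s^3$ and to the relations $q_i(x)s\mu+F_i(x)s^2\nu=0$. Its degree 3 part is spanned by $s^2\mu$ and $s^3\nu$.

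Both elements vanish if $q(x)\ne0$. By smoothness, both vanish if $x\in X$. If $q(x)=0\ne F(x)$, then $s^3\nu=s^3\mu=0$, and $s^2\mu\ne0$ exactly when $x\in\ker q$.

(b) By (a), $R^1_5=A^2R^1_3$. Apply Lemma 2.1.

(c) The forms in $A$ have at most one common zero on $X$. So the complex of sheaves $\wedge^pA^*\otimes T_X(d-3+p)$ is exact in degrees $p\le2$, and its hypercohomology vanishes in these degrees. In the spectral sequence, $E_2^{0,1}$ and $E_2^{1,1}$ therefore inject into $E_2^{2,0}$ and $E_2^{3,0}$. These vanish because $H^0(T_X(1))=H^0(\Omega^2(2))=0$. $\square$

**Lemma 2.4.** *Let $U\subset V$ be a general subspace and $T_U=\{w\in T: z(w)\in S^2U\}$.*

(a) *If $\dim U=4$ or $5$, then $z(T_U)$ contains nondegenerate elements of $S^2U$, and their inverses lie on no quadric cone in $S^2U^*$.*

(b) *If $\dim U=4$, then $y:T_U\to V/U$ is surjective.*

**Proof.** (a) Let $r=\dim\mathcal Q$. The base locus of $\mathcal Q$ in $\mathbb P(U)$ has codimension $r$. Consider the $r$ equations $\langle\mathcal Q,\mathrm{adj}\,g\rangle=0$ on $g\in S^2U^*$; they have degree $\ge3$.

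A degenerate solution has corank $\ge2$, or has its kernel in the base locus. Such solutions have codimension $>r$. By inversion, the nondegenerate solutions form an open subscheme of a linear space of codimension $r$. So the equations define a reduced complete intersection in which the nondegenerate solutions are dense. Its ideal contains no quadric.

(b) Suppose $y_m$ vanishes on $T_U$ for some $0\ne m\in U^\perp$. Then $\mu m\in\nu\,U^\perp V^*+\mathcal J$. Hence, for some $x\ne0$, the smooth curve $X\cap\mathbb P(U)$ lies in
$$\Gamma_x=X\cap\{\partial_xq=\partial_xF=0\}.$$
The variety of pairs $([x],p)$ with $p\in\Gamma_x$ is a $\mathbb P^3$-bundle over $X$, and it maps onto $\mathbb P(V)$. So $\Gamma_x$ is a curve, except for $[x]$ in a set of dimension $\le3$. There it has dimension 2, since $X$ is not a cone.

A surface contains a family of dimension at most 4 of the curves $X\cap\mathbb P(U)$, because four general points of such a curve span $\mathbb P(U)$. So the subspaces $U$ in question form a set of dimension $\le\max(5,3+4)$. The Grassmannian has dimension 8. $\square$

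By (a), for general $\ell$ there is $w\in T$ such that $z(w)$ has kernel $\mathbb C\ell$. At such a point $dP$ is a nonzero multiple of $z_{\ell\ell}$. In particular $P\ne0$ on $T$.

## Section 3. A sextuple point of the theta divisor

We obtain $J(X)$ from a degenerating cubic fivefold. Let $W$ be a 7-dimensional space with a volume form. For $G\in S^3W^*$ put
$$Y_G=\{G=0\},\qquad E_G=S^2W^*/\langle\partial_iG\rangle,\qquad T_G=E_G^*\subset S^2W .$$
Over the cubics which are not cones, $E_G$ is a bundle of rank 21, and the $\partial_iG$ trivialize its determinant. For smooth $G$ the residues $\omega_A=\mathrm{Res}(A\Omega/G^3)$ identify $E_G$ with $H^{3,2}(Y_G)$.

Choose a symplectic basis of $H_5(Y_G,\mathbb Z)$. Let $\tau$ be the period matrix, and $\Pi$ the matrix of $a$-periods of a unimodular basis of $E_G$. Let $\chi$ be the invariant characteristic of Theorem 1.1, and $\Delta$ the discriminant, of degree $7\cdot2^6=448$. Writing $Z\in T_G$ in the basis of $a$-cycles, put
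$$\sigma_G(Z)=\Delta(G)^{-1/8}(\det\Pi)^{-1/2}\,\theta[\chi](Z,\tau).$$
By the transformation formula, $\sigma_G$ is well defined up to an eighth root of unity and the exponential of a quadratic form.

The series $\theta[\chi]$ is a sum over a coset of linear forms $n$ on the lattice of $a$-cycles. Suppose a vanishing cycle $\delta$ lies in this lattice. Then invariance of $\chi$ under the transvection in $\delta$ means that
$$n(\delta)\in\tfrac12+\mathbb Z.\tag{3.1}$$

Let $\mathcal U$ be the set of cubics which are smooth, or have exactly one singular point, a node. Its complement has codimension $\ge2$. A nodal member has the form $G=x_0q+F$, with $q$ nondegenerate and $X$ smooth. Then $E_G=\mathbb Cx_0^2\oplus E$, and
$$Z=\begin{pmatrix}w&{}^ty\\ y&z\end{pmatrix},\qquad u=(y,z)\in T,\qquad\det Z=wP-\tilde P .$$

The blow-up of the node is the hypersurface $\mu q+\nu F=0$ in $\mathbb P(\mathcal O(2)\oplus\mathcal O(3))$, that is, $\mathrm{Bl}_X\mathbb P^5$. For $A\in E$, the form $\omega_A$ becomes the residue form of the Cayley trick on this hypersurface. For every smooth $X$, these residues give an isomorphism $E\to H^{2,1}(X)$, holomorphic in $(q,F)$ [17], [25]. This is the identification meant in Theorem 0.2. We never need to compare it with that of Lemma 2.1.

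Near a nodal $G$, take the vanishing cycle $\delta$ as the first $a$-cycle. Then $\delta^\perp/\delta=H_3(X,\mathbb Z)$. The period $\int_\delta\omega_A$ tends to a nonzero constant times the coefficient of $x_0^2$ in $A$, divided by $\sqrt{\det q}$. So $\Pi$ extends holomorphically and remains invertible.

The entries of $\tau$ also extend, once $\frac1{2\pi i}\log\Delta$ is subtracted from the first diagonal entry. By (3.1), $\sigma$ extends holomorphically, and only the terms with $n(\delta)=\pm\frac12$ survive:
$$\sigma_G=e^{\epsilon w}f_+(u)+e^{-\epsilon w}f_-(u),\qquad\epsilon^2=\mathrm{const}\cdot\det q\ne0.\tag{3.2}$$
Here $f_\pm$ are theta functions of $J(X)$.

**Lemma 3.3.** *For general $G$, the function $\sigma_G$ vanishes at $0$ to order at most 7.*

**Proof.** Take $W=\{\sum x_i=0\}\subset\mathbb C^8$ and the Segre cubic $G_0=\sum x_i^3$. The fivefold $Y_0$ has 35 nodes $p$: the permutations of $(1,1,1,1,-1,-1,-1,-1)$, up to sign. Let $\delta_p$ be the vanishing cycles on a nearby smooth $Y$, and $\Lambda$ the isotropic lattice they span.

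*The lattice $\Lambda$ is primitive.* We must show that $H_5(Y)/\Lambda=H_5(Y_0)$ is torsion free. Projection from a node gives the nodal threefold
$$X_0=\Big\{\sum a_i^2=\sum b_i^2,\ \ \sum a_i^3=\sum b_i^3\Big\},\qquad a,b\in\mathbb C^4,\quad\sum a_i=\sum b_i=0 .$$
It contains the disjoint planes $b=a$ and $b=(a_2,a_3,a_4,a_1)$. A general line of the quadric meeting both planes meets $X_0$ in one further point. So $X_0$ is birational to the flag threefold, and is rational.

By Theorem 1.4, the blow-up of its nodes has torsion free $H_3$. Contracting smooth quadrics does not create torsion in odd homology. So $H_3(X_0)=H_5(\mathrm{Bl}_{X_0}\mathbb P^5)$ is torsion free, and for the same reason so is $H_5(Y_0)$.

*Relations among the $\delta_p$.* With suitable orientations, $\int_{\delta_p}\omega_A\to kA(p)$, where $k\ne0$ is independent of $p$ by symmetry. The tensors $p^2$ span $T_{G_0}$. Indeed, $E_{G_0}$ is the sum of two distinct irreducible $\mathfrak S_8$-modules, generated by $\sum x_i^2$ and $(x_1-x_2)(x_3-x_4)$, and neither quadric vanishes at all nodes. Since $\mathrm{rk}\,\Lambda\le21$, the map $\delta_p\mapsto p^2$ is an isomorphism $\Lambda\otimes\mathbb C\to T_{G_0}$.

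Thus $\frac1{16}\sum x_i^2$ defines a linear form $n_0$ with $n_0(\delta_p)=\frac12$ for all $p$. Choose seven mutually orthogonal nodes $p_j$, the nonconstant rows of a Hadamard matrix. The tensor $\sum p_j^2$ is $\mathfrak S_8$-invariant, so
$$\gamma:=\sum_{j=1}^7\delta_{p_j}=\frac15\sum_p\delta_p .$$

*The limit.* Take a basis of $\Lambda$ as $a$-cycles. Along a general pencil $G_0+sG_1$, the matrix $\tau-\frac{\log s}{2\pi i}\sum\delta_p^2$ is holomorphic. By (3.1), $\theta[\chi]$ is a sum over all $n$ with every $n(\delta_p)\in\frac12+\mathbb Z$. Hence
$$s^{-35/8}\,\theta[\chi]\longrightarrow\sum a_ne^{2\pi i\,n(Z)},\qquad a_n\ne0,$$
where the sum is over those $n$ with every $n(\delta_p)=\pm\frac12$.

For such $n$ we have $n(\gamma)\in\{\pm\frac12,\pm\frac32,\pm\frac52,\pm\frac72\}$, and $n(\gamma)=\frac72$ only for $n=n_0$. On the line $\mathbb C\gamma$ the limit is therefore a nonzero combination of eight exponentials. It vanishes to order at most 7. $\square$

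**Proposition 3.4.** *$\sigma_G(Z)=\kappa\det Z+O(9)$ on $\mathcal U$, with a constant $\kappa\neq0$, and $\sigma_G$ is odd.*

**Proof.** Let $m$ be the generic order of vanishing and $\phi_G$ the term of degree $m$. It is unaffected by the exponential factor. Since $\mathcal U$ is simply connected, $\phi$ is a single valued, $SL(W)$-invariant section of $S^mE_G$. By Hartogs' theorem it extends to all cubics which are not cones.

Under $G\mapsto sG$, each $\omega_A$ is multiplied by $s^{-3}$, $\det\Pi$ by $s^{-63-7}$, and $\Delta^{-1/8}$ by $s^{-56}$. So $\phi$ is homogeneous in $G$ of degree $3m+35-56=3(m-7)$.

Fix a nondegenerate $Z$. Then $G\mapsto\phi_G(Z)$ is holomorphic on the vector space $\{G:Z\in T_G\}$ outside the cones, which have codimension $\ge2$. So it is a polynomial, and $m\ge7$. By Lemma 3.3, $m=7$ and the polynomial is constant. Invariance now gives $\phi_G(Z)=\kappa\det Z$. Finally, $\theta[\chi]$ is even or odd, hence odd. $\square$

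**Proof of Theorem 0.2.** Divide $\sigma$ by $\kappa$. Since $\sigma$ is odd, (3.2) takes the form
$$\sigma_G=\frac{e^{\epsilon w}f(u)-e^{-\epsilon w}f(-u)}{2\epsilon}=\frac{\sinh\epsilon w}{\epsilon}f^{\rm ev}+\frac{\cosh\epsilon w}{\epsilon}f^{\rm odd},\tag{3.5}$$
where $f^{\rm ev},f^{\rm odd}$ are the even and odd parts of a theta function $f$. Comparison with $wP-\tilde P$ gives (a).

(b) Let $q$ be degenerate. The cubic $G=x_0q+F$ is not a cone, and $\det\ne0$ on $T_G$. Trivialize the bundles near $G$, and fix a complement to $\det\cdot S^2E_G$ in $S^9E_G$. For nearby cubics in $\mathcal U$, choose the exponential factor so that the degree 9 term of $\sigma$ lies in this complement. All Taylor coefficients are then single valued, so they extend across $G$ by Hartogs' theorem.

Take nondegenerate $q_k\to q$, with data $\epsilon_k\to0$ and $f_k$ in (3.5). We have shown that (3.5) converges coefficientwise after multiplication by some $\exp(\alpha_kw^2+w\ell_k(u)+Q_k(u))$. In degree 9, the coefficients of $w^3$ and $w^2$ are
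$$(\alpha_k+\epsilon_k^2/6)P\qquad\text{and}\qquad\ell_kP-(\alpha_k+\epsilon_k^2/2)\tilde P .$$
So $\alpha_k$ and $\ell_k$ converge and may be dropped. Absorb $e^{Q_k}$ into $f_k$. Then $f_k^{\rm ev}$ and $f_k^{\rm odd}/\epsilon_k$ converge coefficientwise, to an even series $f=P+O(8)$ and to $-\tilde P+O(9)$.

Write $f_k=e^{h_k}\theta_k$, where $\theta_k$ is a translate of the Riemann theta function by a bounded vector. After passing to a subsequence, $\theta_k$ has a nonzero limit. The identity
$$f_k\theta_k\,dh_k=\theta_k\,df_k-f_k\,d\theta_k$$
shows that $dh_k$ converges. Then $e^{h_k(0)}$ has a nonzero limit. So $f$ is a theta function of $J(X)$, and $f_k\to f$ locally uniformly.

By symmetry of the theta divisor, $f_k(-u)=e^{a_k(u)}f_k(u+b_k)$ with $a_k$ affine. Since $f$ is even and $\Theta$ has trivial stabilizer, we can take $(a_k,b_k)\to0$. Thus
$$-2f_k^{\rm odd}=a_kf+\partial_{b_k}f+o(|a_k|+|b_k|).$$
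The map $(a,b)\mapsto af+\partial_bf$ is injective, again because the stabilizer is trivial. So $(a_k,b_k)/2\epsilon_k$ is bounded, and any limit point $(a,b)$ proves (b).

It remains to prove indecomposability. A decomposition of $J(X)$ gives $T=T_1\oplus T_2$, $f=e^hf_1f_2$, and $P=P_1P_2$ with $P_i$ the leading form of $f_i$. At a smooth point of $\{P=0\}$, the differential $dP$ lies in $T_1^*$ or $T_2^*$. The covectors $z_{\ell\ell}$ form an irreducible family, so we may assume that they all lie in $T_1^*$.

Then $T_2=T_0\ne0$. We are in case (b), $P_2$ is constant, and $f_2(0)\ne0$. The degree 5 term in (b) gives $\partial_bP=0$, so $b\in T_2$. Hence $f$ divides $af+\partial_bf$ near $0$, and $P$ divides $\tilde P$.

But where $z$ has kernel $\mathbb C\ell$, the value of $\tilde P$ is a nonzero multiple of $\ell(y)^2$. This can be made nonzero by adding a multiple of $v$ to $y$, a contradiction. $\square$

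## Section 4. Bilinear equations for the theta function

Fix a very general K3 surface $S$ of type $(2,3)$ in the hyperplane $t=0$. Consider all pairs $(q,F)$ which restrict to fixed equations of $S$ and do not define a cone. Take the quotient by the linear transformations fixing the hyperplane pointwise and by $F\mapsto F+\mathrm{const}\cdot tq$. Counting the coefficients of $t,t^2,t^3$, we obtain
$$B=\mathbb P(1^{14},2^6,3),\qquad\dim B=20,\qquad K_B=-29L,\quad L=\mathcal O_B(1).$$
Let $u_0,\dots,u_{13}$ be the coordinates of weight 1. Where they do not all vanish, there is a family of threefolds $X_b\supset S$. If $X_b$ is smooth, the Kodaira–Spencer map is the isomorphism
$$T_bB=t(\mu V^*\oplus\nu S^2V^*)/t\mathcal J\ \cong\ H^1(T_{X_b}(-S))=E.\tag{4.1}$$

Let $B^1$ be the open subset over which the total space is smooth and $X_b$ has at most one singular point, a node. Among all pairs $(q,F)$, worse singularities occur in codimension 2. Since $S$ is general, $B\setminus B^1$ has codimension $\ge2$.

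A family of principally polarized abelian varieties has a canonical torsor carrying a theta divisor. In our case the local monodromies are primitive transvections. So Mumford's rank one degenerations [22] extend the torsor to a projective family $\pi:M\to B^1$. The variety $M$ is smooth and carries a divisor $\Theta$, preserved by the involution $-1$. We have $K_M=\pi^*(K_B+\lambda)$, where $\lambda$ is the determinant of the extended Hodge bundle $\mathbb E$.

**Lemma 4.2.** *There is a 2-form $\omega$ on $M$, holomorphic on a smooth compactification and anti-invariant under $-1$, for which the smooth fibres are Lagrangian and the contraction $T_bB\to E$ is (4.1).*

**Proof.** The lines on a general $X_b$ generate $J(X_b)$ [5]. So the relative Jacobian is dominated by a variety $\Sigma$ of the same dimension, parametrizing differences of sums of lines. Each line meets $S$ in one point. Let $\omega_\Sigma$ be the corresponding signed sum of pull-backs of the 2-form $\omega_S$.

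Let $\Omega_b$ be the 3-form on $X_b$ with a simple pole on $S$ and residue $\omega_S$. Consider one line $l$, a vertical deformation $a\in H^0(N_l)$, and an arbitrary deformation $e$ of $(X_b,l)$. Choose local trivializations of the family which are the identity on $S$. They give a cocycle $v_{ij}$ in $T_{X_b}(-S)$ and local sections $e_i$ of $N_l$, with $e_i-e_j=v_{ij}$.

The meromorphic 1-forms $\Omega_b(e_i,a,\cdot)$ on $l$ have coboundary $\Omega_b(v_{ij},a,\cdot)$. Their only residue is $\pm\omega_S(e,a)$, at $l\cap S$. By the residue theorem, $\omega_S(e,a)$ equals, up to a universal constant, the pairing of $[v_{ij}]\in E$ with the Abel–Jacobi image of $a$.

So the trace of $\omega_\Sigma$ on the relative Jacobian has the required contraction, up to a constant. Traces and pull-backs preserve holomorphy on smooth compactifications. Take the anti-invariant part, pull it back to the torsor by $x\mapsto x-(-x)$, and rescale. $\square$

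**Lemma 4.3.** *The discriminant has class $186L$, we have $\lambda=29L$, and $\omega$ is symplectic on $M$.*

**Proof.** Map $\Gamma=\mathbb P^1$ to $B$ by general binary forms whose degrees are the weights. The image lies in $B^1$ and is transversal to the discriminant, and $L\cdot\Gamma=1$. The family over $\Gamma$ is $\tilde Y=\mathrm{Bl}_SY$, where $Y\subset\mathbb P^6$ is a smooth fourfold of type $(2,3)$. The Euler numbers of $Y,S,X$ are $90,24,-36$. So there are $90+24+72=186$ nodal fibres.

By Zucker [27], $H^0(\Gamma,\mathbb E\otimes K_\Gamma)$ is the $(3,1)$-part of a subquotient of $H^4(\tilde Y)$. Therefore
$$\lambda\cdot\Gamma-20\le h^0(\mathbb E\otimes K_\Gamma)\le h^{3,1}(Y)+h^{2,0}(S)=8+1 .$$
On the other hand, $\omega^{20}$ is a nonzero section of $K_M=\pi^*(\lambda-29L)$. Since $\mathrm{Pic}\,B^1=\mathbb ZL$, we get $\lambda=29L$, and this section has no zeros. $\square$

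By Theorem 1.1 the very general fibre of $\pi$ is simple, and $\pi$ is not isotrivial. So Theorem 1.2 provides $\bar M$ and the form $\beta$. We keep the notation $\Theta$, $L$ on $\bar M$.

**Lemma 4.4.** $\beta(\Theta,\Theta+2L)=0$.

**Proof.** Put $g=20$, and restrict $M$ to a general complete intersection curve $\Gamma\subset B^1$. Let $\mathcal S$ be the union of the singular loci of the fibres. Each of its components is an abelian variety of dimension $g-1$, principally polarized by $\Theta$, with numerically trivial normal bundle. The sheaf of relative differentials has class $\pi^*\mathbb E-\mathcal O_{\mathcal S}$, and $R\pi_*\mathcal O(\Theta)=\mathcal O$. Grothendieck–Riemann–Roch gives
$$\frac{\Theta^{g+1}}{(g+1)!}=\Big(\frac{29}2-\frac{186}{12}\Big)L\cdot\Gamma=-L\cdot\Gamma .$$
So on $\bar M$ we have $\Theta^{g+1}L^{g-1}=-(g+1)\,\Theta^gL^g\neq0$.

Since $\beta(L,L)=0$, Fujiki's relation reads
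$$(\Theta+sL)^{2g}=\kappa\big(\beta(\Theta,\Theta)+2s\beta(\Theta,L)\big)^g .$$
Comparing the coefficients of $s^{g-1}$ and $s^g$ gives $\beta(\Theta,\Theta)=-2\beta(\Theta,L)$. $\square$

The Hamiltonian vector field of a local equation of $\Theta$ is tangent to $\Theta$. It defines a derivation $\mathcal O_\Theta\to\mathcal O_\Theta(\Theta)$ on $\Theta\cap\bar M_{\rm reg}$, which we denote by a dot.

**Lemma 4.5.** *Let $\varphi=u_i/u_0$ with $i\geq1$. For general $b$, the ratio $\ddot\varphi/\dot\varphi$, computed with any local equation of $\Theta$, is regular on $\Theta_b$.*

**Proof.** The Wronskian $u_0^2\dot\varphi$ is a section of $\mathcal O(\Theta+2L)$ on $\Theta\cap\bar M_{\rm reg}$. It is nonzero, because $\Theta_b$ is not invariant under the Hamiltonian flow of $\varphi$, which is a translation. Let $\sum m_jD_j$ be the closure of its zero cycle. The singular locus of $\bar M$ has codimension $\ge3$, so
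$$\sum m_j\int_{D_j}(\omega\bar\omega)^{19}=\beta(\Theta,\Theta+2L)=0 .$$
Each integrand is nonnegative. Hence $\omega^{19}$ vanishes on each $D_j$.

Suppose $D_j$ dominates $B$. By Theorems 0.2 and 1.3, $\Theta$ is smooth at a general point of $D_j$. There the Hamiltonian field spans the kernel of $\omega|_\Theta$. If it were transversal to $D_j$, then $\omega|_{D_j}$ would be nondegenerate. So it is tangent to $D_j$, and the logarithmic derivative $\ddot\varphi/\dot\varphi$ has no pole along $D_j$. For general $b$ the ratio is thus regular in codimension 1 on the normal variety $\Theta_b$. $\square$

**Proof of Theorem 0.3.** Near a general $b$, take normalized fibre coordinates $w_j$ in which $\Theta$ is $\theta(w,\tau)=0$. Take action coordinates $a_j$ on the base, so that $\omega-\sum dw_j\wedge da_j$ involves only the $da_j$. This difference is closed and anti-invariant, hence zero.

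By (4.1), the vector $\xi\in T_bB=E$ has ordinary Kodaira–Spencer class $t\xi$. So the tensor $c_{jkl}=\frac1{4\pi i}\partial\tau_{kl}/\partial a_j$ is a nonzero multiple of $c^t$. Let subscripts on $\theta$ denote $w$-derivatives. The heat equation reads $\partial\theta/\partial a_j=\sum c_{jkl}\theta_{kl}$.

Let $\zeta\in T$ have components $\partial\varphi/\partial a_j$, and let $\varphi_{jk}$ be the Hessian of $\varphi$. Then
$$\dot\varphi=\theta_\zeta,\qquad\ddot\varphi=\sum\varphi_{jk}\theta_j\theta_k+\sum c_{jkl}(\theta_j\theta_{kl\zeta}-\theta_{kl}\theta_{j\zeta}).$$
Consider the following section of $\mathcal O(2\Theta_b)$:
$$H=\Big((\zeta c)(D)+3\sum\varphi_{jk}D_jD_k\Big)\theta\cdot\theta .$$
Expanding, we find $H\equiv-6\ddot\varphi-2\theta_\zeta\,c(\partial)\theta \pmod\theta$.

By Lemma 4.5, $H/\theta_\zeta$ is a regular section of $\mathcal O_{\Theta_b}(\Theta_b)$. It therefore equals $\theta_\eta$ for some $\eta\in T$. Then $H+\frac12D_\zeta D_\eta\,\theta\cdot\theta$ vanishes on $\Theta_b$, so it is a multiple of $\theta^2$. The 13 functions $u_i/u_0$ give 13 independent vectors $\zeta$. This proves the theorem for a dense set of pairs $(X,t)$.

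For every smooth $X$, the functions $\theta^2$ and $D_iD_j\,\theta\cdot\theta$ ($i\le j$) are linearly independent. Indeed, $\Theta$ is irreducible, and a relation would put the image of its dominant Gauss map in a quadric. So their span varies continuously with $X$. The general case follows by compactness of the Grassmannian. $\square$

## Section 5. Bilinear equations at the sextuple point

**Proposition 5.1.** *Let $c\in S^3T$. Suppose that*
$$(\zeta c)(D)\,P\cdot P=0,\qquad(\zeta c)(D)\,P\cdot\tilde P=0\tag{5.2}$$
*for all $\zeta$ in a 13-dimensional subspace of $T$. Then $c[I_z]=0$ and $c[I]\subset T_0$.*

**Proof.** Let $N\subset E$ be the 7-dimensional annihilator of the subspace. For quadrics $Q,Q'$ put
$$\{Q,Q'\}=\partial_{c[Q]}Q'+\partial_{c[Q']}Q\in E .$$
By the Leibniz rule, all the $\zeta c$ annihilate the quartic $QQ'$ if and only if $\{Q,Q'\}\in N$.

Let $\hat N\subset S^2V^*$ be the preimage of $N$, so $\dim\hat N\le9$. For general $\ell,m,n\in V^*$ we have
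$$\hat N\cap S^2\langle\ell,m\rangle=0,\qquad\hat N\cap\ell\cdot\langle\ell,m,n\rangle=0.\tag{5.3}$$
To see this, recall that a linear space of reducible quadrics has dimension $\le6$. So the reducible members of $\mathbb P(\hat N)$ form a set of dimension $\le7$. Those of rank 2 thus account for a proper subset of the 8-dimensional Grassmannian of planes. The locus $\{[\ell]:\ell^2\in\hat N\}$ lies on 12 independent quadrics, so it contains no hypersurface and misses a general line. This proves the first equality. For general $\ell$, the space $\{\ell':\ell\ell'\in\hat N\}$ has dimension $\le3$ and does not contain $\ell$. This proves the second.

*Step 1: $c[I_z]\subset T_0$.* Fix a general $\ell$ and put $M(m,n)=z_{\ell\ell}z_{mn}-z_{\ell m}z_{\ell n}$. This is a symmetric form on $V^*/\ell$ with values in $I_z$.

Let $w\in T$ be such that $z(w)$ has kernel $\mathbb C\ell$, and let $g$ be the inverse of $z(w)$ on $\ell^\perp$. Write $P(w+h)=P_1+P_2+\cdots$ in powers of $h$. In a basis with $z(w)=\mathrm{diag}(0,1,\dots,1)$, we have $P_1=z_{\ell\ell}$ and $P_2=\mathrm{tr}\,M$. Sylvester's identity gives $P_1P_3=\mathrm{tr}\wedge^2M$. So the quartic term of $P(w+h)P(w-h)$ is a nonzero multiple of
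$$P_2^2-2P_1P_3=\mathrm{tr}(gMgM).$$
By (5.2), each $\zeta c$ annihilates it. By Lemma 2.4(a), this remains true for every symmetric $g$. Taking $g=m^2$ and $g=m^2+n^2$ gives the squares $M(m,n)^2$, which span all quadratic forms in the entries of $M$. Hence
$$\{Q_{\ell m},Q_{\ell n}\}\in N\quad\text{for all }m,n .$$

Take $m,n$ general, and put $\eta=z(c[Q_{\ell m}])$, $\eta'=z(c[Q_{\ell n}])$. The bracket of $Q_{\ell m}$ with itself gives
$$\eta_{mm}\ell^2-2\eta_{\ell m}\ell m+\eta_{\ell\ell}m^2\in\hat N .$$
By (5.3), $\eta$ vanishes on $S^2\langle\ell,m\rangle$, and likewise $\eta'$ on $S^2\langle\ell,n\rangle$. The mixed bracket then gives
$$(\eta_{nn}+\eta'_{mm})\ell^2-2\eta_{\ell n}\ell n-2\eta'_{\ell m}\ell m\in\hat N .$$
By (5.3) again, $\eta_{\ell n}=0$ and $\eta_{nn}=-\eta'_{mm}$. These are identities in $\ell,m,n$.

By symmetry, $c(z_{mn}Q_{\ell m})=0$ as well. Differentiating in $m$ in the direction $n$ gives $\eta_{nn}=-2c(z_{mn}M(m,n))$. This expression is symmetric in $m,n$, so $\eta_{nn}=\eta'_{mm}$. Therefore $\eta=0$.

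*Step 2: $c[I_z]=0$ and $c[I_y]\subset T_0$.* Let $K=\langle\ell,m\rangle$ be general and $U=K^\perp$. Use the indices $1,2$ for $\ell,m$, and put
$$Q=z_{11}z_{22}-z_{12}^2,\qquad Y_1=y_1z_{22}-y_2z_{12},\qquad Y_2=y_2z_{11}-y_1z_{12}.$$
Let $w=(y^0,z^0)$ be a general point of $T_U$, so that $z^0$ has rank 4. Since $S^2K\cap\mathcal Q=0$, we can choose $a\in T$ such that $z(a)$ and $(y^0)^2$ agree on $S^2K$. Put $\Psi=\tilde P-\partial_aP$. Differentiating the first equation (5.2) and using the second, we get $(\zeta c)(D)P\cdot\Psi=0$.

At $w$, both $P$ and $\Psi=\langle\mathrm{adj}\,z,\ y^2-z(a)\rangle$ vanish to order $\ge2$. Up to a common factor, their quadratic terms are
$$Q\qquad\text{and}\qquad 2y^0_1Y_1+2y^0_2Y_2+Q',\quad Q'\in I_z .$$
So each $\zeta c$ annihilates the product of these two quadrics. Step 1 gives $\{Q,Q'\}=0$. By Lemma 2.4(b), $\{Q,Y_1\}$ and $\{Q,Y_2\}$ lie in $N$.

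By Step 1, $c[Q]=(u,0)$ with $u\in\ker q$. Then
$$\{Q,Y_1\}=c(z_{22}Y_1)\,z_{11}-\big(2c(z_{12}Y_1)+u_2\big)z_{12}+\big(c(z_{11}Y_1)+u_1\big)z_{22}.$$
By (5.3), all three coefficients vanish. Similarly $2c(z_{12}Y_2)+u_1=0$. Apply $c$ to the identity $y_1Q=z_{11}Y_1+z_{12}Y_2$. We get $u_1=-\frac32u_1$, so $u_1=0$. Since $\ell$ is general, $u=0$. Thus $c[I_z]=0$.

The tensor $c(y_iz_{jk}z_{lr})$ is now symmetric in its last four indices. The equality $c(z_{22}Y_1)=0$ says that $c(y_\ell z_{mm}^2)=c(y_mz_{\ell m}z_{mm})$ for all $\ell,m$. So the tensor is symmetric in all five indices, which means that $c[I_y]\subset T_0$.

*Step 3: $c[q(y)]\in T_0$.* Let $m\in V^*$ vanish on $\ker q$. By Step 2, $c$ annihilates $y_mI_y$. Contract the identity
$$z_{mn}y_iy_j-z_{ij}y_my_n=y_j(z_{mn}y_i-z_{in}y_m)+y_m(z_{in}y_j-z_{ij}y_n)$$
with the matrix $(q_{ij})$ of $q$. We have $\sum q_{ij}z_{ij}=0$ in $E$, and the forms $\sum_jq_{ij}x_j$ vanish on $\ker q$. Hence $c(z_{mn}\,q(y))=0$ for all $n$.

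So $z(c[q(y)])\in S^2\ker q$. If $q$ is degenerate, then $v^2\notin z(T)$, because $\partial_vF(v)\ne0$. In both cases $z(c[q(y)])=0$. Lemma 2.2 completes the proof. $\square$

## Section 6. Recovering $X$ from its intermediate Jacobian

We now prove Theorem 0.1. Objects attached to $X'$ carry a prime. The isomorphism of Jacobians identifies $T=T'$ and $E=E'$. We use the description of $E$ in Lemma 2.1 for $X$, and the one in Theorem 0.2 for $X'$.

**Lemma 6.1.** *For all $t\in V^*$ we have $c^t[I'_z]=0$ and $c^t[I']\subset T'_0$. In particular $I'_z\subset I$.*

**Proof.** Let $f$ be the theta function given by Theorem 0.2 for $X'$. Translating $\theta$ and multiplying it by $e^h$ changes only the lower order coefficients of the equations in Theorem 0.3. So for each admissible $\zeta$ we have
$$(\zeta c^t+r)(D)f\cdot f=0,$$
with $r$ even of degree $\le2$. The terms of degree 8 give the first equation (5.2) for $X'$.

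If $q'$ is nondegenerate, the terms of degree 9 give the second. If $q'$ is degenerate, note that every $e^{a}f(u+b)$ with $a$ affine satisfies the same equation. Differentiating, we get $(\zeta c^t+r)(D)f\cdot(af+\partial_bf)=0$, whose terms of degree 9 give the second equation (5.2). Now apply Proposition 5.1.

Finally, $R^1_3=V^*E$ is dual to $R^2_4$. So a quadric $Q$ with $c^t[Q]=0$ for all $t$ lies in $I$. $\square$

**Lemma 6.2.** *There is a 5-dimensional space $A$, embedded in both $V^*$ and $V'^*$, such that for $a\in A$ and $\xi\in AR'^1_1$ the product $a\xi\in S^2T$ is the same in $R$ and in $R'$. Moreover, one of the following holds:*

(i) $I'\subset I$;

(ii) *both quadrics are degenerate, $A=v^\perp$ in $V^*$, and $A=v'^\perp$ in $V'^*$.*

**Proof.** If $I'\subset I$, then $C\subset\tilde C'$. By Lemma 2.2 we can take a 5-dimensional $A\subset C\cap C'$, identifying $C=V^*$ and $C'=V'^*$.

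Otherwise take $Q\in I'\setminus I$. The map $t\mapsto c^t[Q]\in T_0'$ is nonzero, so $q'$ is degenerate and the kernel is a hyperplane $A$. The class of $Q$ in $R^2_4$ annihilates $AE$. By Lemma 2.3(a), $q$ is degenerate, $A=v^\perp$, and
$$AE=Q^\perp\cap R^1_3\supset\nu S^3V^* .$$
The inclusion shows that $c^t[Q]\in T_0$. So $T_0=T_0'=\mathbb Ce$.

This argument applies to every $Q\in I'\setminus I$. Hence $c^a\in\tilde C'=C'\oplus\mathbb Ce^3$ for all $a\in A$. Since $e^3\notin C$, projection to $C'$ embeds $A$ in $V'^*$. The two products $a\xi$ differ by a multiple of $\xi(e)\,e^2$.

Both $I$ and $Q$ vanish at $e$, so $e^2\in Q^\perp\cap R^1_3=AE$. Therefore $AE$, computed in $R'$, has dimension at most 33. Lemma 2.3(a) for $X'$ gives $A=v'^\perp$. It follows that $\xi(e)=0$ for all $\xi\in AR'^1_1$. $\square$

**Lemma 6.3.** *For a suitable identification $V=V'$ and suitable equations of $X$, we have $\mathcal J=\mathcal J'$.*

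**Proof.** Let $m'\in R'^1_1$, and define $\phi:A\to E$ by $\phi(a)=am'$. By Lemma 6.2, $a\phi(b)=b\phi(a)$ in $R^1_3$. By Lemma 2.3(c), there is a unique $\iota(m')\in R^1_1$ with
$$am'=a\,\iota(m')\quad\text{for all }a\in A .$$
The same lemma for $X'$ shows that $\iota$ is injective, hence bijective.

Apply Lemma 2.3(c) with $d=0$ to $a\mapsto\iota(a\nu')$. We get $\iota(a\nu')=\kappa a\nu$ with $\kappa\ne0$. After rescaling $F$ and $\nu$, we may assume $\kappa=1$.

Let $t'\in V'^*$. Write $m=\iota(t'\nu')=t\nu+\alpha\mu$ and $\xi=t'^2\nu'\in E$. For $a,b\in A$, the quadric
$$\xi\cdot(ab\nu')-(at'\nu')\cdot(bt'\nu')$$
lies in $I'_z\subset I$. So $ab(\xi\nu-m^2)=0$ in $R^2_4$, and Lemma 2.3(b) gives $\xi\nu=m^2$.

Now $R^2_2=\mathbb C\mu^2\oplus\nu E$, and multiplication by $\nu$ is injective on $E$. Hence $\alpha=0$ and $\xi=t^2\nu$. Thus $t'\mapsto t$ identifies $V'^*$ with $V^*$, extends the identity of $A$, and satisfies $G\nu'=G\nu$ for all $G\in S^2V^*$.

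Since $\iota$ is bijective, $\iota(\mu')=\kappa\mu+\ell\nu$ with $\kappa\ne0$. Replacing $(q,F)$ by $(q/\kappa,\ F-\ell q/\kappa)$, we may assume $\iota(\mu')=\mu$. The two quotient maps $\mu V^*\oplus\nu S^2V^*\to E$ now agree on $\mu A\oplus\nu S^2V^*$.

In case (ii), this subspace contains both kernels $\mathcal J$ and $\mathcal J'$, so they are equal.

In case (i), the quadric $(t\mu')\cdot(ab\nu')-(a\mu')\cdot(tb\nu')$ lies in $I$. So $ab\,\nu(t\mu'-t\mu)=0$ in $R^2_4$ for all $a,b\in A$. By Lemma 2.3(b), $t\mu'=t\mu$ for all $t$. The two quotient maps coincide. $\square$

**Proof of Theorem 0.1.** The space $\mathcal J$ determines $\ker q$, by projection to $\mu V^*$. It determines $\mathcal Q$, by intersection with $\nu S^2V^*$. The members of $\mathcal Q$ which vanish on $\ker q$ are the multiples of $q$. So, after rescaling $(q',F')$ by a common factor, we have $q'=q$.

By Lemma 6.3, all partial derivatives of $F'-F$ now lie in $\mathcal Q$. If $F'=F$ we are done. Otherwise $F'-F$ depends on at most two variables, since $\dim\mathcal Q\le2$. Its derivatives have rank $\le2$, so $q$ is not in their span. Hence $q$ is degenerate and $F'-F=s^3$, with $s^2\in\mathcal Q\setminus\mathbb Cq$. In particular $s(v)\ne0$.

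Since $\partial_vF\in\langle s^2,q\rangle$, we can write
$$F\equiv F_0+\alpha s^3,\qquad F'\equiv F_0+(\alpha+1)s^3\pmod q,$$
where $\partial_vF_0=0$. Neither threefold contains $[v]$, so $\alpha$ and $\alpha+1$ are nonzero. Rescaling the coordinate $s$ fixes $q$ and $F_0$, and carries $X$ to $X'$. $\square$
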